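\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\square$\medbreak}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{A Differentiable Isoembolic Sphere Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
Berger proved that the round sphere has the least volume among closed Riemannian manifolds with a given injectivity radius. Croke proved that a manifold with almost the least volume is homeomorphic to a sphere. Here we prove that it is diffeomorphic to the standard sphere, in every dimension and with no assumption on curvature. More generally, under a lower bound on the injectivity radius, a manifold which is close to a fixed closed manifold in volume and in the Gromov-Hausdorff sense is diffeomorphic to it. Along the way we introduce a weighted volume ratio which is monotone below the injectivity radius, and show that a manifold is almost isotropic wherever this ratio is almost minimal.

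\section{Introduction}

Berger's isoembolic inequality states that a closed Riemannian manifold $M^n$ satisfies
\begin{equation}\label{berger}
\vol(M)\ \ge\ \alpha_n\left(\frac{\inj(M)}{\pi}\right)^n,
\end{equation}
with equality only for round spheres \cite{Be}. Here $\inj(M)$ is the injectivity radius and $\alpha_n$ is the volume of the unit sphere $\SSS^n$. All our manifolds are smooth, connected, complete and without boundary, and $n\ge2$.

It is natural to ask what can be said when (\ref{berger}) is almost an equality. In 1988 Croke showed that $M$ is then homeomorphic to $\SSS^n$ \cite{Cr2}. His theorem leaves open whether $M$ can be an exotic sphere. The finiteness theorem of Grove, Petersen and Wu \cite{GPW} applies to these manifolds as well, but it rests on controlled topology and does not identify the smooth structure. See \cite[Section 6]{CK} for a survey of isoembolic inequalities.

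The difficulty is that nothing is assumed about curvature. With a lower bound on Ricci curvature one has the $C^\alpha$ compactness theorem of Anderson and Cheeger \cite{AC}, which is the usual source of differentiable sphere theorems of this kind (c.f. \cite{TW}). Without such a bound, an exotic structure could in principle be hidden in a ball too small to affect either distances or volume [Example~\ref{hidden}]. In this paper we show that the injectivity radius alone prevents this.

\begin{theorem}\label{SphereThm}
Given $n\ge 2$ there exists $\epsilon=\epsilon(n)>0$ such that every closed Riemannian manifold $M^n$ with
\begin{equation}
\vol(M)\ \le\ (1+\epsilon)\,\alpha_n\left(\frac{\inj(M)}{\pi}\right)^n
\end{equation}
is diffeomorphic to the standard sphere $\SSS^n$.
\end{theorem}

Recall that the {\em embolic volume} $\Emb(M)$ of a closed smooth manifold is the infimum of $\vol/\inj^n$ over all of its Riemannian metrics. Since exotic spheres exist, we have the following immediate consequence.

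\begin{corollary}
If $M^n$ is not diffeomorphic to $\SSS^n$, then $\Emb(M)\ge(1+\epsilon(n))\Emb(\SSS^n)$. In particular the embolic volume is not a homeomorphism invariant.
\end{corollary}

Theorem~\ref{SphereThm} will be deduced from a stability theorem in which the sphere is replaced by any closed manifold. Note that it includes dimension four.

\begin{theorem}\label{StabThm}
Given a closed Riemannian manifold $N^n$ and $i_0>0$ there exists $\epsilon=\epsilon(N,i_0)>0$ such that every closed Riemannian manifold $M^n$ with
\begin{equation}
\inj(M)\ge i_0,\qquad d_{GH}(M,N)<\epsilon,\qquad \vol(M)<\vol(N)+\epsilon
\end{equation}
is diffeomorphic to $N$.
\end{theorem}

Cheeger and Colding proved the corresponding statement for manifolds with a lower bound on Ricci curvature \cite[Theorem A.1.12]{CC}. In their setting the volume hypothesis is automatic. We do not know whether it is automatic here. Our constants $\epsilon$ come from compactness arguments and are not explicit.

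The same method applies when the injectivity radius is infinite. Let $\omega_n$ be the volume of the unit ball in $\RR^n$.

\begin{theorem}\label{FlatThm}
If $M^n$ is simply connected and has no conjugate points, then
\begin{equation}
\limsup_{r\to\infty}\frac{\vol(B_x(r))}{\omega_nr^n}\ \ge\ 1 ,
\end{equation}
and equality holds only if $M$ is isometric to $\RR^n$.
\end{theorem}

For surfaces this was proven, with the lower limit, by Bangert and Emmerich \cite{BE}. In higher dimensions the closest results we know concern universal covers of closed manifolds \cite{Cr3} and asymptotically Euclidean metrics \cite{GMT}.

Our approach comes from Sormani's work on the Friedmann model \cite{So}. She calls a manifold almost isotropic if the distance between $\exp_y(sv)$ and $\exp_y(tw)$ is almost a function of $s$, $t$ and the angle between $v$ and $w$, once a small set of directions has been discarded. Her key observation is that this property, together with a bound on ball packings, can take the place of a curvature bound. The exponential maps restricted to the remaining directions are enough to identify Gromov-Hausdorff limits with space forms, however badly the discarded geodesics behave. We use this idea, although we cannot quote her theorem because our discarded sets are small only in measure.

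To detect a smooth structure we need almost isotropy near every point and at every scale, while our hypotheses concern only the largest scale. The following quantity carries the information downward. Let $I_m=\int_0^{\pi/2}\sin^m\theta\,d\theta$ and set
\begin{equation}\label{qdef}
q(x)=\frac1{I_n}\int_0^{\arcsin x}\sin^n\theta\,d\theta\quad\textrm{for }0\le x\le1,
\qquad q(x)=1\quad\textrm{for }1\le x\le\infty .
\end{equation}
For $k>0$ let $\sn_k(r)=\sin(kr)/k$, and let $\sn_0(r)=r$.

\begin{defn}\label{Thetadef}{\em
Suppose $k>0$ and $\inj(M)\ge\pi/k$. The {\em weighted volume ratio} about $o\in M$ at scale $s\in(0,1/k]$ is
\begin{equation}
\Theta_{o,k}(s)=\frac1{s^n}\int_{B_o(\pi/(2k))}q\left(\frac{s}{\sn_k(d(o,y))}\right)d\vol(y).
\end{equation}}
\end{defn}

\begin{theorem}\label{MonoThm}
The function $\Theta_{o,k}$ is nondecreasing on $(0,1/k]$. Furthermore
\begin{equation}\label{ends}
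\lim_{s\to0}\Theta_{o,k}(s)=\frac{\alpha_n}2
\qquad\textrm{and}\qquad
\Theta_{o,k}(1/k)=k^n\vol\big(B_o(\pi/(2k))\big).
\end{equation}
\end{theorem}

This theorem plays the role which the Bishop-Gromov inequality plays in \cite{CC}, although the monotonicity runs in the opposite direction.

We now describe the contents of the paper. Section~\ref{sectlimits} recalls the intrinsic Reifenberg Theorem of Cheeger and Colding and reduces Theorem~\ref{StabThm} to a statement about sequences [Theorem~\ref{StabThm2}].

In Section~\ref{sectchords} we prove Theorem~\ref{MonoThm} by integrating an elementary inequality over all chords of a ball. Averaging over geodesics with the Liouville measure is the method of Santal\'o, Berger and Croke \cite{Be} \cite{Cr1}. We keep track of the error term, which measures the failure of Clairaut's relation [Lemma~\ref{defect}].

In Section~\ref{sectiso} we show that a small error term forces the law of cosines in most directions. In Section~\ref{sectexp} we use the exponential map in those directions to compare balls with balls in a space form [Theorem~\ref{balls}]. The passage from an averaged law of cosines to a Gromov-Hausdorff estimate by way of a finite net also appears in Colding's work on Ricci curvature \cite{Co}.

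Theorems~\ref{StabThm} and~\ref{SphereThm} are proven in Section~\ref{sectdiff}, and Theorem~\ref{FlatThm} in Section~\ref{sectflat}.

\section{Limits}\label{sectlimits}

We refer to \cite{BBI} for Gromov-Hausdorff convergence and Gromov's Compactness Theorem. Balls $B_x(r)$ are open and carry the restricted distance.

\begin{defn}{\em
A Riemannian manifold $M^n$ is {\em $(\delta,r_0)$-Reifenberg} if
\begin{equation}
d_{GH}\big(B_x(r),\,B_0(r)\subset\RR^n\big)<\delta r\qquad\forall x\in M,\ \forall r\in(0,r_0].
\end{equation}}
\end{defn}

A closed Riemannian manifold has this property for every $\delta>0$, with $r_0$ depending on $\delta$ and on the manifold. The following is contained in \cite[Theorems A.1.2 and A.1.3]{CC}. Note that it has no curvature hypothesis.

\begin{theorem}[Cheeger-Colding]\label{Reif}
There exists $\delta(n)>0$ with the following property. If closed Riemannian manifolds $M^n$ and $N^n$ are both $(\delta(n),r_0)$-Reifenberg and $d_{GH}(M,N)<\delta(n)r_0$, then they are diffeomorphic.
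\end{theorem}

So our task is to find an $r_0$ which is uniform along a sequence.

\begin{theorem}\label{StabThm2}
Suppose closed Riemannian manifolds $M_i^n$ with $\inj(M_i)\ge i_0>0$ converge in the Gromov-Hausdorff sense to a closed Riemannian manifold $N^n$, and $\limsup\vol(M_i)\le\vol(N)$. Then for every $\delta>0$ there exists $r_0>0$ such that $M_i$ is $(\delta,r_0)$-Reifenberg for all large $i$.
\end{theorem}

\noindent{\bf Proof that Theorem~\ref{StabThm2} implies Theorem~\ref{StabThm}:}
If Theorem~\ref{StabThm} fails, there is a sequence as in Theorem~\ref{StabThm2} with no $M_i$ diffeomorphic to $N$. Take $\delta=\delta(n)$ and decrease $r_0$ until $N$ is also $(\delta,r_0)$-Reifenberg. For large $i$ this contradicts Theorem~\ref{Reif}.
\qed

\begin{example}\label{hidden}{\em
The bound on the injectivity radius cannot be omitted. Let $\Sigma^n$ be an exotic sphere. Remove a small ball from the round $\SSS^n$ and glue in a rescaled copy of $\Sigma$ minus a ball. As the scale decreases to $0$ we obtain metrics on $\Sigma$ which converge to $\SSS^n$ both in volume and in the Gromov-Hausdorff sense.}
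\end{example}

\section{Chords and Weighted Volumes}\label{sectchords}

In this section we prove Theorem~\ref{MonoThm}. We begin with the calculation which explains the choice of $q$. Let $dv$ be the invariant probability measure on $S^{n-1}$, write $a_+=\max\{a,0\}$, and set
\begin{equation}
h(x)=\int_{S^{n-1}}\left(\frac{|v_1|}{\sqrt{1-x^2}}-1\right)_+dv\quad\textrm{for }0\le x<1,
\qquad h(x)=-1\quad\textrm{for }x\ge1 .
\end{equation}

\begin{lemma}\label{kernel}
The function $q$ is absolutely continuous, $q(x)\le C(n)x^{n+1}$, and
\begin{equation}\label{ode}
xq'(x)-nq(x)=nh(x)\qquad\forall x\neq1 .
\end{equation}
Furthermore
\begin{equation}\label{mass}
\int_{\RR^n}q(1/|z|)\,dz=\omega_n\int_0^1q'(x)x^{-n}\,dx=\frac{\alpha_n}2 .
\end{equation}
\end{lemma}

\Pf
On $[0,1)$ we have $q'(x)=x^n/(I_n\sqrt{1-x^2})$, which gives the first two claims. Equation (\ref{ode}) is clear for $x>1$. For $x=\sin\beta<1$ we use the reduction formula
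\[
(n-1)\int_0^\beta\sin^{n-2}\theta\,d\theta=n\int_0^\beta\sin^n\theta\,d\theta+\sin^{n-1}\beta\cos\beta
\]
and its special case $(n-1)I_{n-2}=nI_n$ to get
\begin{align*}
h(x)&=\frac1{I_{n-2}}\int_0^\beta\left(\frac{\cos\theta}{\cos\beta}-1\right)\sin^{n-2}\theta\,d\theta\\
&=\frac1{nI_n}\left(\frac{\sin^{n+1}\beta}{\cos\beta}-n\int_0^\beta\sin^n\theta\,d\theta\right).
\end{align*}
This is (\ref{ode}). The first equality in (\ref{mass}) is Fubini's Theorem. The middle term equals $\pi\omega_n/(2I_n)$, and $2I_n\alpha_n=\alpha_{n+1}=2\pi\omega_n$.
\qed

For the rest of this section fix $k>0$ with $\inj(M)\ge\pi/k$, fix $o\in M$, and write
\[
R=\frac{\pi}{2k},\qquad B=B_o(R),\qquad r=d(o,\cdot),\qquad\rho=\sn_k(r).
\]
So every geodesic of length at most $2R$ is minimizing, and $r$ is smooth on $B\setminus\{o\}$. On $B$ the function $\rho$ increases with $r$ and satisfies $2r/\pi\le\rho<1/k$.

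For $A\subset M$ let $SA$ be the set of unit vectors based in $A$. Let $\gamma_v$ be the geodesic with initial vector $v$ and let $\phi_t(v)=\gamma_v'(t)$. The flow $\phi_t$ preserves the Liouville measure $d\lambda=dv\,d\vol$, in which each unit tangent sphere has mass one.

\begin{defn}{\em
For $v\in SB$ let $J_v$ be the connected component of $0$ in $\gamma_v^{-1}(B)$. We call $\gamma_v|_{J_v}$ the {\em chord} of $v$. If $v$ is based at $y$, we set
\begin{equation}
b(v)=\min_{t\in J_v}\rho(\gamma_v(t)),\qquad p(v)=\rho(y)\sqrt{1-\langle\nabla r,v\rangle^2},
\end{equation}
with $p(v)=0$ when $y=o$.}
\end{defn}

Note that $|J_v|\le2R$. Otherwise the chord would contain a minimizing segment of length $2R$ with both ends in the open ball $B$. Thus every chord is minimizing, and $r=R$ at both of its ends. On the sphere of curvature $k^2$, Clairaut's relation says that $p=b$.

For $c\in(0,1/k)$ define $g_c:SB\to[-1,\infty)$ by
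\begin{equation}
g_c(v)=\left(\frac{|\langle\nabla r,v\rangle|}{\sqrt{1-c^2/\rho^2}}-1\right)_+\ \textrm{ where }\rho>c,
\qquad g_c(v)=-1\ \textrm{ where }\rho\le c .
\end{equation}
The average of $g_c$ over a unit tangent sphere is $h(c/\rho)$.

\begin{lemma}\label{chord}
For all $v\in SB$ we have $\int_{J_v}g_c(\phi_tv)\,dt\ge0$.
\end{lemma}

\Pf
If $b(v)>c$ the integrand is nonnegative, so assume $b(v)\le c$. Define $r_c\in(0,R)$ by $\sn_k(r_c)=c$, and for $x\in[r_c,R]$ let
\begin{equation}\label{Udef}
U(x)=\int_{r_c}^x\frac{d\xi}{\sqrt{1-c^2/\sn_k^2(\xi)}}=\frac1k\arccos\left(\frac{\cos kx}{\cos kr_c}\right).
\end{equation}
Then $U(r_c)=0$ and $U(R)=R$. Wherever $r(\gamma_v(t))>r_c$ we have
\[
g_c(\phi_tv)+1\ \ge\ \left|\frac{d}{dt}U(r(\gamma_v(t)))\right| .
\]
On an initial subinterval of $J_v$ the function $r$ runs from $R$ to its first value $r_c$. On a final subinterval it runs from its last value $r_c$ back to $R$. Each of these contributes at least $R$ to the integral of $g_c+1$, and $g_c+1\ge0$ elsewhere. So $\int_{J_v}(g_c+1)\,dt\ge2R\ge|J_v|$.
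\qed

\begin{lemma}\label{Dpos}
The function $D(c)=\int_Bh(c/\rho)\,d\vol$ satisfies
\begin{equation}\label{Dbound}
D(c)\ \ge\ \int_{\{p<c<b\}}\frac{c^2-p^2}{2\rho^2}\,d\lambda\ \ge\ 0 .
\end{equation}
\end{lemma}

\Pf
Let $A=\{v\in SB:b(v)\le c\}$. The map $(v,t)\mapsto(\phi_tv,-t)$ preserves the set $\{v\in A,\ t\in J_v\}$, the measure $d\lambda\,dt$ and the function $|J_v|$. Since $g_c\ge-1$ and $\lambda(A)<\infty$, Tonelli's Theorem and Lemma~\ref{chord} give
\[
\int_Ag_c\,d\lambda=\int_A\frac1{|J_v|}\int_{J_v}g_c(\phi_tv)\,dt\,d\lambda(v)\ \ge\ 0 .
\]
Thus $D(c)=\int_{SB}g_c\,d\lambda\ge\int_{\{b>c\}}g_c\,d\lambda$. On $\{b>c\}$ we have $\rho>c$, so $g_c\ge0$. If in addition $p<c$, then
\[
g_c=\frac{\sqrt{\rho^2-p^2}-\sqrt{\rho^2-c^2}}{\sqrt{\rho^2-c^2}}\ \ge\ \frac{c^2-p^2}{2\rho^2},
\]
which gives (\ref{Dbound}).
\qed

\noindent{\bf Proof of Theorem~\ref{MonoThm}:}
By (\ref{ode}), the derivative of $c^{-n}q(c/\rho)$ with respect to $c$ is $nc^{-n-1}h(c/\rho)$. Since $h\ge-1$ we may integrate in either order, so
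\begin{equation}\label{deriv}
\Theta_{o,k}(s_2)-\Theta_{o,k}(s_1)=n\int_{s_1}^{s_2}\frac{D(c)}{c^{n+1}}\,dc\ \ge\ 0
\qquad\textrm{for }0<s_1<s_2\le1/k .
\end{equation}
To compute the limit at $0$, substitute $y=\exp_o(sz)$ in Definition~\ref{Thetadef}. The Jacobian of $\exp_o$ is bounded on $B_0(R)$, and $q(s/\rho)\le C\min\{1,|z|^{-n-1}\}$. So the limit is (\ref{mass}) by dominated convergence. Finally, when $s=1/k$ we have $q(s/\rho)=1$ on all of $B$.
\qed

\begin{corollary}\label{volbounds}
For all $s\in(0,1/k]$ and all finite $t\in(0,\inj(M)/2]$,
\begin{equation}
\vol\{y\in B:\rho(y)\le s\}\le s^n\,\Theta_{o,k}(s),\qquad
\vol(B_o(t))\ge\frac{\alpha_n}2\left(\frac{2t}\pi\right)^n .
\end{equation}
\end{corollary}

\Pf
The first inequality holds because $q(s/\rho)=1$ where $\rho\le s$. For the second, apply Theorem~\ref{MonoThm} with $\pi/(2t)$ in place of $k$.
\qed

The second inequality is the local form of (\ref{berger}) conjectured by Berger (see \cite[Section 6]{CK}); Croke proved it with a smaller constant \cite{Cr1}. For us it is a tool. What we need most from (\ref{deriv}) is the information it gives at intermediate scales.

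\begin{lemma}\label{defect}
For all $s\in(0,1/k]$,
\begin{equation}
\int_{\{v\in SB:\ \rho\le s\}}(b-p)_+^3\,d\lambda\ \le\ \frac6n\,s^{n+3}\left(\Theta_{o,k}(s)-\frac{\alpha_n}2\right).
\end{equation}
\end{lemma}

\Pf
Take $s_2=s$ and $s_1\to0$ in (\ref{deriv}), insert (\ref{Dbound}), and integrate first in $c$. A vector with $p<b\le\rho\le s$ contributes
\[
n\int_p^b\frac{c^2-p^2}{2\rho^2c^{n+1}}\,dc\ \ge\ \frac{n}{2s^{n+3}}\int_p^b(c-p)^2\,dc=\frac{n(b-p)^3}{6s^{n+3}},
\]
and all other contributions are nonnegative.
\qed

\section{Almost Isotropy in Most Directions}\label{sectiso}

In this section and the next, $M_i^n$ is a sequence of manifolds with $\inj(M_i)\ge\pi/k_i$ and $0<k_i\le1$. We treat two cases at once:
\begin{itemize}
\item[(a)] $k_i=1$ for all $i$. We then set $k=1$, $R=\pi/2$ and $Y=\SSS^n$.
\item[(b)] $k_i\to0$. We then set $k=0$, $R=1/k=\infty$ and $Y=\RR^n$.
\end{itemize}
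Given $o\in M_i$, the chords and the functions $r,\rho,b,p$ are defined using the ball $B_o(R_i)$, where $R_i=\pi/(2k_i)$.

As in \cite{So}, let $F(\theta,s,t)$ be the distance in $Y$ between the ends of two geodesics of lengths $s$ and $t$ which leave a common point at an angle $\theta$. We measure how far $M_i$ is from obeying this law of cosines.

\begin{defn}{\em
Let $v$ be a unit vector at $y\in B_o(R_i)\setminus\{o\}$, and let $\theta(v)$ be the angle between $v$ and $\exp_y^{-1}(o)$. The {\em isotropy error} of $v$ with respect to $o$ is
\begin{equation}
e_o(v)=\max_{0\le t\le1/4}\big|\,d(o,\exp_y(tv))-F(\theta(v),d(o,y),t)\,\big| .
\end{equation}}
\end{defn}

Note that $e_o\le1/2$ by the triangle inequality, and that $\cos\theta(v)=-\langle\nabla r,v\rangle$. For $v\in SB_o(1)$ and $1\le L<R$ we set
\begin{align}
E_o(v)&=\int_{-1/4}^{1/4}e_o(\phi_\tau v)\,d\tau,\\
Z_{o,L}(v)&=\int_{\{t\in J_v:\ r(\gamma_v(t))<L\}}(b-p)^3_+(\phi_tv)\,dt .
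\end{align}
We first study one geodesic in each $M_i$.

\begin{lemma}\label{onegeod}
Let $o_i\in M_i$ and $v_i\in SB_{o_i}(1)$. If $Z_{o_i,L}(v_i)\to0$ for every $L\in[1,R)$, then $E_{o_i}(v_i)\to0$.
\end{lemma}

\Pf
It suffices to show that every subsequence has a further subsequence with this property, so we pass to subsequences freely. Let $r_i(t)=d(o_i,\gamma_{v_i}(t))$. These functions are $1$-Lipschitz and $r_i(0)<1$, so $J_{v_i}\supset[1-R_i,R_i-1]\supset[-1/2,1/2]$. Since chords are minimizing,
\begin{equation}\label{tri}
|t-t'|\le r_i(t)+r_i(t')\qquad\forall t,t'\in J_{v_i}.
\end{equation}
In particular the minimum of $r_i$ on $J_{v_i}$ is attained at some $t_i\in[-2,2]$.

We may assume that $t_i\to t_0$, that $r_i\to r_\infty$ locally uniformly on $\RR$, and that the intervals $J_{v_i}$ converge to a closed interval $J$. In case (a), $|J|\le\pi$ and $r_\infty=\pi/2$ at both ends of $J$. In case (b), $J=\RR$. The minimum of $r_\infty$ on $J$ is $r_*=r_\infty(t_0)\le1$, and $b(v_i)\to b_*=\sn_k(r_*)$. Define
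\[
f(x)=\sqrt{1-b_*^2/\sn_k^2(x)}\quad\textrm{if }b_*>0,\qquad f\equiv1\quad\textrm{if }b_*=0 .
\]

We claim that on compact subsets of $\{t\in J:r_\infty(t)<R\}$,
\begin{equation}\label{speed}
\big(|r_i'|-f(r_\infty)\big)_+\to0\quad\textrm{in }L^1 .
\end{equation}
This is trivial if $b_*=0$. Otherwise let $p_i(t)=p(\phi_tv_i)$. Since $b$ is constant along a chord, our hypothesis implies that $\min\{p_i,b(v_i)\}\to b_*$ in measure on such compact sets. Now (\ref{speed}) follows from
\[
|r_i'|=\sqrt{1-\frac{p_i^2}{\sn_{k_i}^2(r_i)}}\ \le\ \sqrt{1-\frac{\min\{p_i,b(v_i)\}^2}{\sn_{k_i}^2(r_i)}} .
\]

By (\ref{speed}), $|r_\infty'|\le f(r_\infty)$ almost everywhere on $\{r_\infty<R\}\cap J$. Let $U(x)=\int_{r_*}^xd\xi/f(\xi)$. As in (\ref{Udef}),
\[
U(x)=\arccos\frac{\cos x}{\cos r_*}\ \textrm{ in case (a)},\qquad U(x)=\sqrt{x^2-r_*^2}\ \textrm{ in case (b)}.
\]
The function $u=U\circ r_\infty:J\to[0,R]$ is continuous, and it is locally $1$-Lipschitz wherever $0<u<R$. So it is $1$-Lipschitz on $J$. Also $u(t_0)=0$.

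We next show that
\begin{equation}\label{straight}
u(t)=|t-t_0|\qquad\forall t\in J .
\end{equation}
In case (a) this is forced, because $u=\pi/2$ at both ends of an interval of length at most $\pi$. In case (b), the Lipschitz bound gives $r_\infty(t_0\pm T)\le\sqrt{T^2+r_*^2}$, while (\ref{tri}) says that these two values add up to at least $2T$. Hence $r_\infty(t_0\pm T)=T+o(1)$ as $T\to\infty$, and so $u(t_0\pm T)=T+o(1)$. But $T-u(t_0\pm T)$ is nonnegative and nondecreasing in $T$, so it vanishes identically.

Equation (\ref{straight}) says that $\cos r_\infty=\cos r_*\cos(t-t_0)$ in case (a), and that $r_\infty^2=r_*^2+(t-t_0)^2$ in case (b). So $r_\infty$ is the distance from a point of $Y$ along a unit speed geodesic of $Y$. Therefore
\begin{equation}\label{model}
r_\infty(\tau+t)=F\big(\arccos(-r_\infty'(\tau)),\,r_\infty(\tau),\,t\big)
\end{equation}
whenever $|\tau|\le1/4$, $\tau\ne t_0$ and $0\le t\le1/4$.

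It remains to show that the angles converge. Let $\sigma(t)$ be the sign of $t-t_0$, so that $\sigma r_\infty'=f(r_\infty)$. On $[-1/2,1/2]$ we have $r_\infty\le3/2<R$, so by (\ref{speed}) the positive part of $\sigma(r_i'-r_\infty')$ tends to $0$ in $L^1$. The integral of $\sigma(r_i'-r_\infty')$ over this interval also tends to $0$, because $r_i\to r_\infty$ uniformly. Thus $r_i'\to r_\infty'$ in $L^1([-1/2,1/2])$, and along a subsequence almost everywhere.

By (\ref{model}) and the continuity of $F$, we get $e_{o_i}(\phi_\tau v_i)\to0$ for almost every $\tau\in[-1/4,1/4]$. The lemma follows by bounded convergence.
\qed

\begin{lemma}\label{mostdir}
Let $o_i\in M_i$ and suppose $\Theta_{o_i,k_i}(s)\to\alpha_n/2$ for every $s\in(0,1/k)$. Then the volumes of the balls $B_{o_i}(1)$ are bounded, and
\begin{equation}
\int_{SB_{o_i}(3/4)}e_{o_i}\,d\lambda\to0 .
\end{equation}
\end{lemma}

\Pf
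Given $L\in[1,R)$, choose $s\in(\sn_k(L),1/k)$. For large $i$ we have $L<R_i$, $s\le 1/k_i$, and $\rho\le s$ on $B_{o_i}(L)$. So the volume bound follows from Corollary~\ref{volbounds}.

By (\ref{tri}), only times $|t|\le L+1$ contribute to $Z_{o_i,L}$. So the invariance of $\lambda$ and Lemma~\ref{defect} give
\[
\int_{SB_{o_i}(1)}Z_{o_i,L}\,d\lambda\ \le\ 2(L+1)\int_{SB_{o_i}(L)}(b-p)_+^3\,d\lambda\ \to\ 0 .
\]
The left hand side still tends to $0$ if $L$ is replaced by a sequence $L_i$ tending slowly enough to $R$.

Suppose that for some $\eta>0$ the set $\{v\in SB_{o_i}(1):E_{o_i}(v)>\eta\}$ has measure greater than $\eta$ for infinitely many $i$. By Markov's inequality we can choose $v_i$ in these sets with $Z_{o_i,L_i}(v_i)\to0$. Since $Z_{o,L}$ is nondecreasing in $L$, this contradicts Lemma~\ref{onegeod}.

So $E_{o_i}\to0$ in measure. These functions are uniformly bounded and so are the volumes, hence the integral of $E_{o_i}$ over $SB_{o_i}(1)$ tends to $0$. Finally, $\phi_\tau(SB_{o_i}(1))$ contains $SB_{o_i}(3/4)$ when $|\tau|\le1/4$, so
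\[
\frac12\int_{SB_{o_i}(3/4)}e_{o_i}\,d\lambda\ \le\ \int_{SB_{o_i}(1)}E_{o_i}\,d\lambda ,
\]
which completes the proof.
\qed

\section{Almost Isotropy and Exponential Maps}\label{sectexp}

We now discard the directions in which the isotropy error is large. The exponential map may behave arbitrarily in those directions, but the remaining ones are dense enough to recover all distances. Fix $a=1/10$ and a point $*\in Y$.

\begin{theorem}\label{balls}
Let $x_i\in M_i$ and suppose that
\begin{equation}\label{hyp}
\sup_{o\in B_{x_i}(a)}\Theta_{o,k_i}(s)\to\frac{\alpha_n}2\qquad\forall s\in(0,1/k).
\end{equation}
Then $d_{GH}\big(B_{x_i}(a),\,B_*(a)\subset Y\big)\to0$.
\end{theorem}

\Pf
By Theorem~\ref{MonoThm} and (\ref{hyp}), Lemma~\ref{mostdir} applies to every sequence $o_i\in B_{x_i}(a)$. So its conclusion holds uniformly for such points.

Fix $\eta\in(0,1/100)$ and let $\Lambda_i$ be a maximal $\eta$-separated subset of $B_{x_i}(a)$. The volume of $B_{x_i}(1)$ is bounded above, and the volumes of balls of radius $\eta/2$ are bounded below by Corollary~\ref{volbounds}. So the cardinality of $\Lambda_i$ is bounded independently of $i$. Since $B_{x_i}(\eta)\subset B_o(3/4)$ for all $o\in\Lambda_i$,
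\[
\int_{SB_{x_i}(\eta)}\ \sum_{o\in\Lambda_i}e_o\ d\lambda\to0 .
\]
The volume of $B_{x_i}(\eta)$ is bounded below. Hence there are points $y_i\in B_{x_i}(\eta)\setminus\Lambda_i$ such that the average of $\sum_oe_o$ over the unit sphere at $y_i$ tends to $0$.

Call a unit vector $v$ at $y_i$ {\em good} if $e_o(v)<\eta$ for all $o\in\Lambda_i$. The measure of the remaining directions tends to $0$. So for large $i$ every unit vector at $y_i$ is within an angle $\eta$ of a good one. Fix such an $i$ and drop it from the notation.

Identify $T_yM$ with $T_*Y$ by a linear isometry, and note that $\exp_*$ is $1$-Lipschitz. Define $\Phi:\Lambda\to Y$ by $\Phi=\exp_*\circ\exp_y^{-1}$. The definition of a good vector $v$ says that
\begin{equation}\label{good}
\big|\,d(o,\exp_y(tv))-d_Y(\Phi(o),\exp_*(tv))\,\big|<\eta\qquad\forall o\in\Lambda,\ \forall t\in[0,1/4].
\end{equation}

We first check that $\Phi$ almost preserves distances. Given $o'\in\Lambda$, let $t=d(y,o')<1/4$ and choose a good $v$ within an angle $\eta$ of $\exp_y^{-1}(o')$. Then $d_Y(\Phi(o'),\exp_*(tv))\le\eta$. So (\ref{good}) applied to $o'$ gives $d(o',\exp_y(tv))\le2\eta$. Applying (\ref{good}) to any other $o\in\Lambda$, we conclude that
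\begin{equation}\label{distort}
\big|\,d(o,o')-d_Y(\Phi(o),\Phi(o'))\,\big|\le4\eta .
\end{equation}

Next we check that $\Phi$ is almost onto. Every point of $B_*(a)$ is within $2\eta$ of a point $\exp_*(tv)$ with $v$ good and $0\le t<a-\eta$. The point $\exp_y(tv)$ lies in $B_x(a)$, so it is within $\eta$ of some $o\in\Lambda$. By (\ref{good}), $\Phi(o)$ is within $2\eta$ of $\exp_*(tv)$. Since also $\Phi(\Lambda)\subset B_*(a+\eta)$, the Hausdorff distance between $\Phi(\Lambda)$ and $B_*(a)$ is at most $4\eta$.

Combining this with (\ref{distort}) and the fact that $\Lambda$ is $\eta$-dense, we get $d_{GH}(B_x(a),B_*(a))\le7\eta$. This holds for all large $i$, and $\eta$ was arbitrary.
\qed

Monotonicity now lets us pass from one scale to all smaller scales.

\begin{corollary}\label{epsreg}
Given $n$ and $\delta>0$ there exists $\epsilon=\epsilon(n,\delta)>0$ with the following property. Suppose $\inj(M^n)\ge\pi/\kappa$ for some $\kappa>0$, and for some $s\in(0,1/\kappa]$
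\begin{equation}
\Theta_{o,\kappa}(s)\le\frac{\alpha_n}2+\epsilon\qquad\forall o\in M .
\end{equation}
Then $M$ is $(\delta,\epsilon s)$-Reifenberg.
\end{corollary}

\Pf
If not, there are $\epsilon_i\to0$ and corresponding $M_i$, $\kappa_i$, $s_i$, together with balls $B_{x_i}(r_i)$ of radius $r_i\le\epsilon_is_i$ whose distance from the Euclidean ball is at least $\delta r_i$. The weighted volume ratio is unchanged when the distances, $s$ and $1/\kappa$ are multiplied by the same constant. So we may rescale to have $r_i=a$.

Then $1/\kappa_i\ge s_i\ge a/\epsilon_i\to\infty$, and we are in case (b) with $k_i=\kappa_i$. For fixed $s$ and large $i$, Theorem~\ref{MonoThm} gives
\[
\frac{\alpha_n}2\le\Theta_{o,k_i}(s)\le\Theta_{o,k_i}(s_i)\le\frac{\alpha_n}2+\epsilon_i\qquad\forall o\in M_i .
\]
Thus (\ref{hyp}) holds, and Theorem~\ref{balls} contradicts the choice of the balls.
\qed

\section{Diffeomorphism Types}\label{sectdiff}

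We can now prove Theorem~\ref{StabThm2}, which implies Theorem~\ref{StabThm}.

\medskip
\noindent{\bf Proof of Theorem~\ref{StabThm2}:}
After rescaling we may assume $i_0=\pi$. For $s\in(0,1]$ define a continuous function on $[0,\infty)$ by
\[
K_s(t)=s^{-n}\,q\left(\frac{s}{\sin(\min\{t,\pi/2\})}\right).
\]
By Theorem~\ref{MonoThm},
\begin{equation}\label{Ks}
\frac{\alpha_n}2\ \le\ \Theta_{o,1}(s)\ \le\ \int_{M_i}K_s(d(o,y))\,d\vol(y)\qquad\forall o\in M_i .
\end{equation}
For $t\le\operatorname{diam}(N)$ we have $K_s(t)\le C\min\{s^{-n},st^{-n-1}\}$. Using normal coordinates on $N$ and (\ref{mass}), we see that every continuous function $\psi$ on $N$ satisfies
\begin{equation}\label{approxid}
\lim_{s\to0}\int_NK_s(d(z,y))\,\psi(z)\,d\vol(z)=\frac{\alpha_n}2\,\psi(y)\quad\textrm{uniformly in }y\in N .
\end{equation}

Choose Borel maps $f_i:M_i\to N$ which distort distances by at most $\epsilon_i$ and have $\epsilon_i$-dense images, where $\epsilon_i\to0$. Let $\mu_i$ be the push forward under $f_i$ of the volume measure of $M_i$.

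We claim that $\mu_i$ converges weakly to the volume measure of $N$. Let $\mu$ be the limit of a subsequence, so that $\mu(N)\le\vol(N)$. Passing to the limit in (\ref{Ks}) gives
\[
\int_NK_s(d(z,y))\,d\mu(y)\ge\frac{\alpha_n}2\qquad\forall z\in N,\ \forall s\in(0,1].
\]
Multiply by a continuous function $\psi(z)\ge0$, integrate over $N$, and let $s\to0$. By (\ref{approxid}) we get $\int\psi\,d\mu\ge\int\psi\,d\vol$. So $\mu$ dominates the volume measure. Its total mass is no larger, which proves the claim.

Now take $\epsilon=\epsilon(n,\delta)$ from Corollary~\ref{epsreg}. By (\ref{approxid}) with $\psi=1$, we can fix $s$ such that
\[
\int_NK_s(d(z,y))\,d\vol(y)\le\frac{\alpha_n}2+\frac\epsilon2\qquad\forall z\in N .
\]
The functions $K_s(d(z,\cdot))$ are uniformly bounded and equicontinuous, so their integrals against $\mu_i$ converge uniformly in $z$. Since $K_s$ is uniformly continuous and $\epsilon_i\to0$, for large $i$ the right hand side of (\ref{Ks}) is at most $\alpha_n/2+\epsilon$ for all $o\in M_i$. By Corollary~\ref{epsreg} these $M_i$ are $(\delta,\epsilon s)$-Reifenberg.
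\qed

\noindent{\bf Proof of Theorem~\ref{SphereThm}:}
Suppose the theorem is false. After rescaling, there are closed manifolds $M_i$ with $\inj(M_i)=\pi$ and $\vol(M_i)\to\alpha_n$, none of which is diffeomorphic to $\SSS^n$.

Given $o\in M_i$, follow any geodesic from $o$ for time $\pi$ to reach a point $o'$ with $d(o,o')=\pi$. The balls of radius $\pi/2$ about $o$ and $o'$ are disjoint. So Theorem~\ref{MonoThm}, applied at both points, gives
\begin{equation}\label{pinch}
\frac{\alpha_n}2\le\Theta_{o,1}(s)\le\vol(B_o(\pi/2))\le\vol(M_i)-\frac{\alpha_n}2\qquad\forall s\in(0,1].
\end{equation}
The right hand side tends to $\alpha_n/2$. Thus we are in case (a), and (\ref{hyp}) holds for every choice of $x_i$.

By Corollary~\ref{volbounds}, the number of disjoint balls of any given radius in $M_i$ is uniformly bounded. In particular the diameters are bounded. By Gromov's Compactness Theorem a subsequence converges to a compact length space $X$, whose diameter is at least $\pi$.

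By Theorem~\ref{balls}, every closed ball of radius $a$ in $X$ is isometric to a closed ball of radius $a$ in $\SSS^n$. The isometry matches the centers, since the center of the spherical ball is its only point within distance $a$ of all the others. So $X$ is a closed Riemannian manifold of constant curvature $1$. That is, $X=\SSS^n/\Gamma$ for a finite group $\Gamma$ acting freely by isometries.

If two orbits $\Gamma x$ and $\Gamma y$ are at distance $\pi$, then $\Gamma y=\{-x\}$. So $\Gamma$ is trivial and $X=\SSS^n$. Now Theorem~\ref{StabThm} with $N=\SSS^n$ shows that the $M_i$ in this subsequence are eventually diffeomorphic to $\SSS^n$, which is a contradiction.
\qed

\section{Manifolds without Conjugate Points}\label{sectflat}

\noindent{\bf Proof of Theorem~\ref{FlatThm}:}
Here $\inj(M)=\infty$, so $\Theta_{o,k}$ is defined for every $k>0$. Let $m$ be the upper limit in the theorem, which does not depend on the base point. We may assume $m<\infty$. Then for each $o$ the ratio $\vol(B_o(t))/t^n$ is bounded for $t>0$. Set
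\begin{equation}\label{Theta0}
\Theta_{o,0}(s)=\frac1{s^n}\int_Mq\left(\frac s{d(o,y)}\right)d\vol(y)
=\int_0^1q'(\xi)\,\xi^{-n}\,\frac{\vol(B_o(s/\xi))}{(s/\xi)^n}\,d\xi .
\end{equation}

Suppose $k_i\to0$ and $o_i\to o$, and fix $s$. The integrands defining $\Theta_{o_i,k_i}(s)$ are dominated by the integrable function $C(1+d(o,y))^{-n-1}$. Thus
\begin{equation}\label{limk}
\Theta_{o_i,k_i}(s)\to\Theta_{o,0}(s).
\end{equation}
So by Theorem~\ref{MonoThm}, $\Theta_{o,0}$ is nondecreasing and at least $\alpha_n/2$. Letting $s\to\infty$ in (\ref{Theta0}), and using Fatou's Lemma and (\ref{mass}), we obtain
\[
\frac{\alpha_n}2\ \le\ \Theta_{o,0}(s)\ \le\ m\,\frac{\alpha_n}2\qquad\forall o\in M,\ \forall s>0 .
\]
Hence $m\ge1$.

If $m=1$, then $\Theta_{o,0}(s)=\alpha_n/2$ for all $o$ and $s$. Fix $x\in M$ and take $M_i=M$, $x_i=x$ and $k_i=1/i$. Closed balls are compact, so (\ref{limk}) implies (\ref{hyp}). By Theorem~\ref{balls}, the closed ball of radius $a$ about $x$ is isometric to a Euclidean ball. So $M$ is flat. Being complete and simply connected, it is isometric to $\RR^n$.
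\qed

\end{document}
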